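\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\def\pr{\partial}
\def\R{\mathbb{R}}
\def\diag{\mathrm{diag}}
\def\tr{\mathrm{tr}\,}

\begin{document}

\title{Non-uniqueness for the two-dimensional Euler equations\\ at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compactly supported initial vorticity of vanishing mean oscillation for which the unforced $2D$ Euler equation has infinitely many weak solutions that conserve energy, and infinitely many that dissipate it. The vorticity is smooth away from one point and lies in $W^{1,p}$ for every $p<2$. The main step is to show that the flow can turn smooth vorticity with small BMO norm into a velocity field with large log-Lipschitz norm in a short time.
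\end{abstract}

\section{Introduction and the Main Statement}

We study the incompressible Euler equation on $\R^2$,
\begin{equation}\label{eq:Euler}
\pr_t u+\mathrm{div}(u\otimes u)+\nabla p=0,\qquad \mathrm{div}\,u=0,
\end{equation}
and its vorticity form
\begin{equation}\label{eq:vort}
\pr_t\omega+u\cdot\nabla\omega=0,\qquad u=\mathcal K*\omega,\qquad \mathcal K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
A weak solution of \eqref{eq:Euler} is \emph{admissible} if its kinetic energy does not exceed the initial energy at almost every time. For bounded, compactly supported $\omega_0$ of mean zero, Yudovich's argument \cite{Y1} gives uniqueness among all bounded admissible solutions. The reason is that the velocity stays log-Lipschitz, that is,
\[
\|u\|_{LL}:=\sup_{x\neq y}\frac{|u(x)-u(y)|}{|x-y|\ln(e+|x-y|^{-1})}<\infty .
\]

A space for the vorticity is \emph{critical} if it scales like $L^\infty$. The standard examples are $H^1$, the Besov spaces $B^0_{\infty,q}$, and BMO. The seminorm of BMO is the supremum over $r>0$ of
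\[
\mathrm{osc}_r\,\omega:=\sup_{B\text{ a disc of radius }r}\ \frac1{|B|}\int_B\Big|\omega-\frac1{|B|}\int_B\omega\Big| ,
\]
and VMO is the subspace where $\mathrm{osc}_r\,\omega\to0$ as $r\to0$. Compactly supported vorticity in any of these spaces has a log-Lipschitz velocity at the initial time. Bourgain and Li \cite{BL} proved that $H^1$ regularity is not propagated, and Elgindi and Jeong \cite{EJ} gave a short proof. Their examples have bounded vorticity, so the solution loses regularity but remains unique. In this paper we show that uniqueness itself can fail in a critical space.

Our first result says that the bound behind Yudovich's theorem is destroyed by data which are small in BMO.

\begin{theorem}\label{thm:inflation}
For every $\epsilon>0$ there are $\omega_0\in C_c^\infty(\R^2)$, supported in $\{|x|<\epsilon\}$, and $0<t<\epsilon$ such that the solution of \eqref{eq:vort} satisfies
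\[
\|\omega_0\|_{BMO}<\epsilon\qquad\text{and}\qquad\|u(t)\|_{LL}>\epsilon^{-1}.
\]
\end{theorem}

The main result follows from a quantitative and stable form of this statement.

\begin{theorem}\label{thm:main}
There is $\alpha>0$ with the following property. For every $\epsilon>0$ there is a mean-zero $\omega_0$, supported in the unit disc, smooth away from the origin and belonging to $W^{1,p}(\R^2)$ for all $1\le p<2$, such that
\begin{equation}\label{eq:osc}
\mathrm{osc}_r\,\omega_0\le\epsilon\,\big(\ln(e+1/r)\big)^{-\alpha}\qquad\text{for all }r>0,
\end{equation}
and such that \eqref{eq:Euler} with initial velocity $\mathcal K*\omega_0$ has, on $[0,1]$,
\begin{enumerate}
\item[(i)] an energy-conserving solution with vorticity in $L^\infty_t(L^1\cap L^q)$ for all $q<\infty$;
\item[(ii)] infinitely many bounded weak solutions which conserve energy, and infinitely many admissible ones whose energy is strictly decreasing.
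\end{enumerate}
In (ii) the energy is evaluated outside a null set of times.
\end{theorem}

By \eqref{eq:osc}, $\omega_0$ lies in VMO and in $B^0_{\infty,q}$ for $q>1/\alpha$. For comparison, the equation is globally well-posed for vorticity in $B^{2/p}_{p,1}$ \cite{V1} and in $W^{2,1}$ \cite{DJ}. Uniqueness is also known for several classes of unbounded vorticity \cite{Y2,V2}, among them subspaces of BMO in which the averages on nested discs grow very slowly \cite{BK,BH}. In $B^0_{\infty,q}$ with $1<q<\infty$, strong ill-posedness in the sense of \cite{BL} was proved by Shikh Khalil \cite{SK}.

The closest non-uniqueness results concern Lebesgue spaces, which are supercritical. Vishik \cite{V3} treated the forced equation. Mengual \cite{M} obtained non-unique admissible solutions from power-law vortices in $L^p$, $p<\infty$, by convex integration. Recently Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ} obtained unforced non-uniqueness with vorticity in $L^p$ at all times. Choi's datum belongs to every $L^p$ with $p<\infty$. To our knowledge, no non-uniqueness was known for vorticity in BMO, or in any other critical space.

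Two limitations should be stated. First, the solutions in (ii) come from convex integration, as in \cite{M}, and we claim no bound on their vorticity. In this respect our conclusion is weaker than those of \cite{Ch,Co,HQSZ}, while our data are more regular. Second, we do not reach $\omega_0\in H^1$.

In the constructions just cited, vortices whose oscillation is arbitrarily large are placed in the initial data. This is impossible in BMO, so the flow has to create them. A function of small BMO norm can take a large value $A$ on a thin horizontal sheet, provided it decays logarithmically across the sheet. A long vertical stretching turns the sheet into a vertical stripe, with oscillation $A$ across it. A weak shear then displaces a short piece of the stripe, and reversing the stretching turns that piece into a pair of vortices. We do this at many scales simultaneously, and the strains of the pairs add up to far more than the log-Lipschitz bound allows.

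Several tools are borrowed. We use the expansion of the velocity near a point of symmetry due to Kiselev and \v Sver\'ak \cite{KS}, and a background flow of Bahouri--Chemin type \cite{BC}. The reduction to an equation in the logarithm of the radius is in the spirit of \cite{EJ,E}. Nested layers of vorticity and a topological choice of initial parameters appear, for example, in \cite{CMO} and \cite{Ch} respectively. The last step is the convex integration theorem of De Lellis and Sz\'ekelyhidi \cite{DS,Sz}.

\begin{nota}
We write $|f|_p$ for the $L^p(\R^2)$ norm and $B_R$ for the disc of radius $R$ about the origin. A function is \emph{even} if $\omega(-x)=\omega(x)$, and \emph{odd-odd} if it is odd in each variable. The letters $C,c$ denote positive constants which are independent of the large parameter $n$ and may change from line to line.
\end{nota}

\section{Proof of Theorem \ref{thm:inflation}}

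We fix a large integer $C_0$, to be chosen in the proof of Lemma \ref{lem:large}. For large $n$ put
\[
P=n^{C_0},\quad L=P^{100},\quad A=n^{12},\quad m=n^{13},\quad N=L/n,\quad \tau=n^2/L,\quad \Lambda_*=LP^{10}.
\]
Whenever a bound $n^C$ appears, the exponent does not depend on $C_0$. Note that $\ln L=o(n)$. The vorticity will have size $A$, BMO norm $O(1/n)$, and length scales down to $e^{-CL}$. The log-Lipschitz bound thus corresponds to a strain of order $L/n$, and we shall produce a strain larger than $nL$.

For even, bounded, compactly supported $\omega$, the gradient at the origin of the velocity generated outside $B_\rho$ is
\begin{equation}\label{eq:strain}
M_\rho[\omega]=\begin{pmatrix}-S&E\\E&S\end{pmatrix},\qquad
S=-\frac1\pi\int_{|y|>\rho}\frac{y_1y_2}{|y|^4}\,\omega,\qquad
E=\frac1{2\pi}\int_{|y|>\rho}\frac{y_2^2-y_1^2}{|y|^4}\,\omega .
\end{equation}
The following is a form of the Key Lemma of \cite{KS}.

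\begin{lemma}\label{lem:key}
Let $\omega$ be as above, $u=\mathcal K*\omega$, and $M_\rho=M_\rho[\omega]$. Then
\begin{align}
|u(x)-M_\rho x-\mathcal K*(\omega1_{B_\rho})(x)|&\le C|\omega|_\infty|x|^2/\rho\qquad(|x|\le\rho/2),\label{eq:keya}\\
|u(x)-M_\rho x|&\le C|\omega|_\infty|x|\,\big(1+|\ln(\rho/|x|)|\big).\label{eq:keyb}
\end{align}
If $\omega$ is odd-odd, then $|u_i(x)/x_i-(M_{|x|})_{ii}|\le C|\omega|_\infty(1+\ln(|x|/|x_i|))$ for $i=1,2$.
\end{lemma}

\begin{proof}
The velocity generated outside $B_\rho$ vanishes at the origin, and its second derivatives are $O(|\omega|_\infty/\rho)$ in $B_{\rho/2}$. This gives \eqref{eq:keya}. Taking $\rho=2|x|$ and using $|M_\rho-M_{\rho'}|\le C|\omega|_\infty|\ln(\rho/\rho')|$ gives \eqref{eq:keyb}. For the last claim, split $\omega$ at radius $2|x|$. The $i$-th velocity component of each part vanishes on $\{x_i=0\}$, and the inner part is log-Lipschitz at scale $|x|$.
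\end{proof}

We shall also use the perturbed equation
\begin{equation}\label{eq:pert}
\pr_t\omega+(u+D(t)x+e)\cdot\nabla\omega=\mathrm{curl}\,f,\qquad u=\mathcal K*\omega,
\end{equation}
where $D$ is traceless, $e$ is divergence-free near $\mathrm{supp}\,\omega$, and $f$ has compact support.

\begin{lemma}\label{lem:stab}
On a time interval of length at most $2$, let $\omega$ solve \eqref{eq:pert} and let $\bar\omega$ solve it with $e=f=0$. Assume that both are compactly supported and bounded by $A'$, that $\int\omega=\int\bar\omega$, and that $\int(|D|+|\nabla\bar u|_\infty)\,dt\le\Gamma$. Let $\eta$ be the sum of the initial value of $|u-\bar u|_2$ and $\sup_t(|\omega e|_2+|f|_2)$. Then
\[
|u-\bar u|_2\le2e^\Gamma\eta,\qquad|u-\bar u|_\infty\le C(A'e^\Gamma\eta)^{1/2}.
\]
Trajectories of the two flows with a common starting point stay within $2e^\Gamma(\sup|u-\bar u|+\sup|e|)$ of each other.
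\end{lemma}

\begin{proof}
Up to a gradient, $z=u-\bar u$ satisfies
$\pr_tz=f-\omega e^\perp-\omega z^\perp-(\mathrm{curl}\,z)(\bar u+Dx)^\perp$.
Testing with $z$ and integrating by parts gives
$\frac d{dt}|z|_2\le(|D|+|\nabla\bar u|_\infty)|z|_2+|\omega e|_2+|f|_2$.
The rest follows from Gronwall's inequality and $|z|_\infty^2\le C|z|_2|\mathrm{curl}\,z|_\infty$.
\end{proof}

\subsection{The background flow}

The background flow stretches vertically for a unit time and then turns around quickly.

\begin{lemma}\label{lem:back}
There are times $0<t_0<t_1<t_2<t_3\le7\tau$ and a smooth odd-odd solution $\omega^{\rm out}$ of \eqref{eq:vort} on $[-1,t_3]$, supported in $\{e^{-2L}\le|x|\le e^{2L}\}$, with
\[
|\omega^{\rm out}|\le C/n,\qquad|\nabla\omega^{\rm out}|\le e^{CL},\qquad|\nabla u^{\rm out}|\le L .
\]
Its velocity gradient at the origin is $D(t)=\dot s(t)\,\diag(-1,1)$, where
\begin{enumerate}
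\item[(a)] $e^{2s(t_0)}=1$, $e^{2s(t_1)}=\Lambda_*$, $e^{2s(t_3)}=n^5$, and $\dot s\ge1/\tau$ on $[-1,t_0]$;
\item[(b)] $\int_{t_0}^{t_1}(\dot s)_-+\int_{t_1}^{t_3}(\dot s)_+\le1/P$;
\item[(c)] the set $J=\{t:e^{2s(t)}\ge\Lambda_*P^{-5}\}$ is an interval with right endpoint $t_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first quadrant put $\nu=\frac12\ln(x_1/x_2)$ and $\mu=-\frac1{2L}\ln(x_1x_2)$, and prescribe
\[
\omega^{\rm out}(0)=-n^{-1}\psi(\mu)f_0(\nu/n).
\]
Here $0\le\psi\in C_c^\infty(0,1)$ is positive on $[\frac14,\frac34]$, with integral $\pi/2$. The smooth function $f_0$ is supported in $[-L/n-1,3]$ and has bounded $C^1$ norm. It equals $1-\sigma$ for $\sigma\in[-1,2]$, is nonnegative on $(-\infty,1]$, and is at least $1$ on $[-L/n,0]$.

Let $S_\rho$ be the entry $S$ of $M_\rho[\omega^{\rm out}]$. Then
\begin{equation}\label{eq:S0}
\dot s=S_0=-\frac{2L}\pi\iint\frac{\omega^{\rm out}}{\cosh^2(2\nu)}\,d\nu\,d\mu ,
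\end{equation}
and by Lemma \ref{lem:key} each trajectory obeys
\begin{equation}\label{eq:traj}
\dot\nu=-S_{|x|}+O\big((1+|\nu|)/n\big),\qquad L\dot\mu=O\big((1+|\nu|)/n\big).
\end{equation}
A continuity argument gives the stated support and $|S_\rho|\le CL/n$. The gradient bounds follow from the usual logarithmic estimate for $|\nabla u|_\infty$.

Consider $t<0$. The particles where $f_0<0$ start with $\nu\ge n$. As long as they have $\nu\ge n/2$, we have $S_\rho\ge-1$ for all $\rho$. By \eqref{eq:traj} they therefore keep $\nu\ge n/2$ on $[-1,0]$. A particle with $|\nu|\le1$ and $\mu\in[0.4,0.6]$ at a time $t<0$ consequently has $-CL/n\le\nu\le C$ and $\mu\in[0.3,0.7]$ at time $0$. It carries vorticity at most $-c/n$, and \eqref{eq:S0} gives $\dot s\ge cL/n$ on $[-1,0]$.

For $0\le T\le7$ let $\sigma(\mu,T)=n^{-1}\int_0^{\tau T}S_{e^{-L\mu}}\,dt$. While $-\frac12\le\sigma\le\frac32$, \eqref{eq:traj} shows that particles with $|\nu|\le Cn$ are displaced in $\nu$ by $-n\sigma+O(\tau)$. The other particles contribute $O(1)$ to $S_\rho$. Since $\cosh^{-2}(2\nu)$ is even with integral one, we obtain
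\[
\pr_T\sigma(\mu,T)=\frac2\pi\int_0^\mu\psi(\mu')\big(1-\sigma(\mu',T)\big)\,d\mu'+O(n/L),\qquad\sigma(\mu,0)=0 .
\]
Without the error term, the solution is $1-J_0(2\sqrt{\Psi T})$, where $\Psi=\frac2\pi\int_0^\mu\psi$ and $J_0$ is the Bessel function. It takes values in $[0,1.41]$. By Gronwall's inequality, $\dot s$ differs by $O(1)$ from the derivative of $n(1-J_0(2\sqrt{t/\tau}))$.

On $[0,7\tau]$ the latter function increases to a nondegenerate maximum, near $t=3.67\tau$, and then decreases. Let $t_1$ be the point of that maximum, and fix the additive constant in $s$ by $e^{2s(t_1)}=\Lambda_*$. As $1\ll\ln\Lambda_*\ll n$, the times $t_0,t_2,t_3$ exist and satisfy (a)--(c).
\end{proof}

\subsection{The vorticity inside the background flow}

We now solve \eqref{eq:pert} with this $D$ and with $e=f=0$. We label a particle by its initial horizontal position and its vertical position at the turning time:
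\[
\xi=e^{s(-1)}x_1(-1),\qquad\zeta=e^{-s(t_1)}x_2(t_1).
\]
The vorticity will be a prescribed function of these labels. Put $r_k=L^{-1000k}$ and $\rho_k=L^{500}r_k$, so that $r_N\ge e^{-L}$. Define
\begin{equation}\label{eq:Omega}
\Omega(\xi,\zeta)=\sum_{k=1}^N\Omega_k(\xi/r_k,\zeta/r_k),
\end{equation}
where
\[
\Omega_k(X,Y)=Af_1(|X|-P)\chi(Y)+a_k\kappa\,h'(Y)\,\varphi\Big(\frac X{\Lambda_*P^{10}}\Big)+b_k\frac{n^{15}}P\,g\big(L^{50}\Lambda_*^{-1/2}X,\,L^{50}\Lambda_*^{1/2}Y\big).
\]
We call these three terms the $k$-th \emph{stripe}, \emph{shear} and \emph{corrector}. For $k\le n^{14}$ we omit the stripe and the shear. The ingredients are as follows.
\begin{itemize}
\item $f_1\not\equiv0$ is smooth, odd and supported in $[-2,2]$, with $|f_1|\le1$ and $Xf_1(X)\ge0$. Also $\chi(Y)=(1-m^{-1}\ln_+(|Y|/3))_+$.
\item $h$ is smooth and odd. On $Y>0$ it equals $1$ on $[1,2]$ and vanishes outside $[1-1/P,2+1/P]$. It satisfies $|h'|\le CP$ and $|h''|\le CP^2$.
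\item $\varphi$ is a fixed even cutoff equal to $1$ on $[-1,1]$, and $\kappa=P/\int_Je^{2s}\,dt\le CPL/\Lambda_*$. The shear is thus bounded by $CP^2L/\Lambda_*=CP^{-8}$.
\item $0\le g\not\equiv0$ is smooth and even, with support in $\{1<|X|<2,\ |Y|<1/4\}$.
\item $a_k\in[\frac12,2]$ and $b_k\in[-1,1]$ are parameters.
\end{itemize}

The labels depend on the solution, so we need a fixed point argument. Put
\[
K=Ln^{30}/P,\qquad\delta=n^{50}/P,\qquad\vartheta(t)=\min\{1,\max\{e^{s(t)+2m},L^{-5}\}\}.
\]
Let $\mathcal U$ be the convex set of continuous, odd, divergence-free fields $u$ on $[-1,t_1]\times\R^2$ with $|\nabla u|\le K$ and $|\pr_1u|\le K\vartheta(t)$. For $u\in\mathcal U$, compute the labels $\xi(t,x)$ and $\zeta(t,x)$ with the flow of $Dx+u$.

\begin{lemma}\label{lem:labels}
For $u\in\mathcal U$ we have
\begin{equation}\label{eq:labels}
\nabla\xi=e^s(e_1+O(\delta)),\qquad\nabla\zeta=e^{-s}(e_2+O(\delta)),\qquad|\pr_1\zeta|\le\delta\vartheta e^{-s}.
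\end{equation}
For all values of the parameters, $\omega=\Omega(\xi,\zeta)$ satisfies $\mathcal K*\omega\in\mathcal U$ and $\|\omega(-1)\|_{BMO}\le C/n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:back}, $\int K\vartheta\,dt\le CKm\tau=o(\delta)$. Along trajectories, the gradient of a label solves $\dot q=-(D+\nabla u)^Tq$.

The ratio $\pr_2\xi/\pr_1\xi$ vanishes at $t=-1$. It is damped forward in time at the rate $2\dot s+O(K)$ and forced by $O(K)$. Hence it is $O(K\tau)$.

The ratio $\pr_1\zeta/\pr_2\zeta$ vanishes at $t_1$. It is damped backward in time at the same rate and forced by $O(K\vartheta)$. Since $\vartheta(t')\le C\vartheta(t)e^{s(t')-s(t)}$ for $t'\ge t$, it is $O(K\tau\vartheta)$.

Because $\pr_2u_2=-\pr_1u_1$, the logarithmic derivatives of $e^{-s}\pr_1\xi$ and $e^s\pr_2\zeta$ are now $O(K\vartheta)$. This proves \eqref{eq:labels}.

Let $\omega'$ be one stripe, shear or corrector, and let $a$ be its amplitude. By \eqref{eq:labels}, it lies in at most two curved boxes of width $W$ and height $H$. These are $e^{-s}$ and $e^s$ times its dimensions in the labels. Moreover $H/W\le Ce^{2s+m}$ and $|\nabla\omega'|\le Ca\,e^m/\min(W,H)$.

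The vorticity at distance about $R$ from $x$, localized by a smooth cutoff, contributes to $\pr_i(\mathcal K*\omega')(x)$ at most
\begin{equation}\label{eq:dyadic}
CR^{-2}\int_{|y-x|<CR}|\omega'|.
\end{equation}
By cancellation, all distances below $R$ together contribute at most $C(a+R|\nabla\omega'|_\infty)$. The quantity \eqref{eq:dyadic} is at most $Ca\min(W,H)/R$. Summing over dyadic $R$ gives $|\nabla\mathcal K*\omega'|\le Cam$. Furthermore, $x$ is at distance at least $cPW$ from every stripe but one, and each such stripe contributes $O(A/P)$. The total is at most $CAm+CN(A+n^{15}m)/P\le K$.

When $\vartheta<1$ we have $H/W\le Ce^{-2m}\vartheta$. By \eqref{eq:labels}, $|\pr_1\omega'|\le Ca\delta\vartheta e^m/H$, and the integral of $|\pr_1\omega'|$ on every vertical line is at most $Ca\delta\vartheta$. We estimate $\mathcal K*\pr_1\omega'$ with these two bounds at distances below $HL^{10}$, and use \eqref{eq:dyadic} beyond. This gives
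\[
|\pr_1\mathcal K*\omega'|\le Ca(m\delta\vartheta+L^{-10}).
\]
For all stripes but one, only the second term is present. The total is at most
$C(A+Nn^{15}/P)m\delta\vartheta+CNAL^{-10}\le K\vartheta$.
Thus $\mathcal K*\omega\in\mathcal U$.

At $t=-1$ the sum of all shears and correctors is $O(n^{15}/P)$, and $\xi$ is a multiple of $x_1$. The function $|\zeta|$ is comparable to a multiple of the distance to a Lipschitz graph, so $\|\ln|\zeta|\|_{BMO}\le C$. Hence $\|\chi(\zeta/r_k)\|_{BMO}\le C/m$.

Consider a disc of radius $R$ meeting a stripe of width $W$ and height $H$. If $R\le W/m$, the disc meets no other stripe, and the mean oscillation is at most $CA/m=C/n$. If $R>W/m$, the mean of the absolute value of this stripe is at most $CAmH/W\le L^{-2}$, because $s(-1)\le-1/\tau$. Summing over the stripes completes the proof.
\end{proof}

Given $u\in\mathcal U$ and the parameters, continue $\omega=\Omega(\xi,\zeta)$ from $t_1$ to $t_3$ by \eqref{eq:pert}. Put
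\[
M_k=D+M_{\rho_k}[\omega]=\begin{pmatrix}-S_k&E_k\\E_k&S_k\end{pmatrix}.
\]
Let $z_k$ solve $\dot z_k=M_kz_k$ with $z_k(t_0)=e_2$. Let $x^k(t)$ be the trajectory of the \emph{marked particle}, whose labels are $r_k(P,3/2)$. Consider the map
\begin{equation}\label{eq:map}
u\mapsto\mathcal K*\omega,\qquad a_k\mapsto a_k+x^k_1(t_3),\qquad b_k\mapsto b_k+(z_{k+1})_1(t_3),
\end{equation}
where the new parameters are projected onto $[\frac12,2]$ and $[-1,1]$.

We give $\mathcal U$ the topology of locally uniform convergence. Lipschitz flows, and Yudovich solutions, depend continuously on their data, so the map is continuous. Its image is equicontinuous, because the functions $\Omega(\xi,\zeta)$ are uniformly Lipschitz in $(t,x)$ with uniformly bounded supports. By the Schauder--Tychonoff theorem it has a fixed point.

From now on $\omega$ is the corresponding even solution of \eqref{eq:pert} on $[-1,t_3]$. It satisfies $|\omega|\le2A$. Since $A\tau\le1$, the logarithmic estimate on $[t_1,t_3]$ gives
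\begin{equation}\label{eq:crude}
\mathrm{supp}\,\omega\subset B_{e^{CL}},\qquad|\nabla\omega|\le e^{CL},\qquad\int_{-1}^{t_3}(|D|+|\nabla u|_\infty)\,dt\le CL .
\end{equation}

\subsection{Growth of the strain}

In this subsection $t\in[t_0,t_3]$. Put
\[
\Lambda_k(t)=\Lambda_*\exp\Big(2\int_{t_1}^tS_k\Big),\qquad w_k=\Lambda_k^{-2},\qquad\theta_k=\int_{t_0}^{t_3}|E_k|\,dt .
\]
Fix a small absolute constant $\epsilon_0>0$. We call $k$ \emph{good} if
\begin{enumerate}
\item[(G1)] $\theta_k\le P^{-1/2}$;
\item[(G2)] $S_k=\dot s-Q_k+R_k$, where $Q_k\ge0$ vanishes for $t<t_2$ and $\int|R_k|\le P^{-1/2}$;
\item[(G3)] $w_k(t_3)\le\epsilon_0$;
\item[(G4)] $z_k(t_3)$ is vertical.
\end{enumerate}
There is no vorticity outside $B_{\rho_1}$, because the stripes with $k\le n^{14}$ were omitted. So $M_1=D$, and $1$ is good.

\begin{lemma}\label{lem:layer}
If $k\le N$ is good, then (G4) holds for $k+1$, and
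\begin{equation}\label{eq:layer}
M_{k+1}-M_k=1_{\{k>n^{14}\}}1_{\{t>t_2\}}\,c_0Aw_k\Big[\diag(1,-1)+O(w_k+\theta_k)\Big]+O(n^C/P),
\end{equation}
where $c_0>0$ depends only on $f_1$.
\end{lemma}

\begin{proof}
Write $r=r_k$, $\Lambda=\Lambda_k$ and $\theta=\theta_k$. By (G2), (G3) and Lemma \ref{lem:back}, the function $\ln\Lambda$ increases up to $t_1$ and decreases afterwards, up to errors $O(P^{-1/2})$. Also $\frac12\le\Lambda\le2e^{2s}$, and $\Lambda=(1+o(1))e^{2s}$ on $J$. For $k\le n^{14}$, Steps 3--5 below are not needed.

\medskip
\noindent\textbf{Step 1: coordinates.} For a solution of $\dot z=M_kz$, the ratios $p=z_1/z_2$ and $q=z_2/z_1$ satisfy
\begin{equation}\label{eq:ric}
\dot p=-2S_kp+E_k(1-p^2),\qquad\dot q=2S_kq+E_k(1-q^2).
\end{equation}
The first equation is damped as time moves towards $t_1$, and the second as time moves away from $t_1$. By (G4), $z_k$ has $p=O(\theta)$ at all times. The solution which is horizontal at $t_1$ has $q=O(\theta)$ at all times. Suitable multiples of these solutions are the columns of a matrix
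\[
F(t)=(I+O(\theta))\,\diag(\Lambda^{-1/2},\Lambda^{1/2}),\qquad\det F=1,\qquad F(t_1)e_1=\Lambda_*^{-1/2}e_1 .
\]
Introduce coordinates $y=(X,Y)$ by $x=rF(t)y$. Then $Y=\zeta/r$ at time $t_1$. On $[t_0,t_1]$, \eqref{eq:keyb} gives $|M_k-D|\le C(K+A)$. Hence $F(t_0)=I+O(\delta)$.

In these coordinates the flow $M_kx$ disappears. The Biot--Savart kernel becomes $\mathcal K_F=\frac1{2\pi}\nabla^\perp\ln|Fy|$, and
\begin{equation}\label{eq:KF}
|\mathcal K_F|\le\frac{C\Lambda}{|X|+\Lambda|Y|},\qquad|\nabla\mathcal K_F|\le\frac C{Y^2}.
\end{equation}
A velocity bounded by $\varsigma|x|$ produces
\begin{equation}\label{eq:convert}
|\dot X|\le C\varsigma(|X|+\Lambda|Y|),\qquad|\dot Y|\le C\varsigma(|X|/\Lambda+|Y|).
\end{equation}
The kernel in \eqref{eq:strain} becomes $O(\Lambda/(X^2+\Lambda^2Y^2))$.

\medskip
\noindent\textbf{Step 2: negligible vorticity.} By \eqref{eq:keyb}, the total velocity differs from $M_kx$ by $O(A|x|\ln L)$ for $L^{-600}\le|x|/r\le L^{600}$. Since $\int|M_k|\le\ln\Lambda_*+C$, the distance of a particle from the origin changes by a factor at most $L^2$ in this range. In particular, no vorticity with index less than $k$ enters $B_{\rho_k}$.

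Call \emph{tracked} the particles of the $k$-th stripe with $|Y(t_0)|\le L^{50}$. Let $\omega^\flat$ be the vorticity in $B_{\rho_k}$ other than the tracked particles and the $k$-th shear and corrector. At time $t_0$, the $j$-th stripe occupies area at most $Cr_jR$ in $B_R$. The shears and correctors with index greater than $k$ lie in the disc of radius $L^2r_{k+1}$. By area preservation,
\[
\int_{B_R}|\omega^\flat|\le L^{-40}R^2\qquad\text{for }R\ge\rho_{k+1}.
\]
The $k$-th corrector obeys the same bound for $R\ge r$.

It follows that $\omega^\flat$ contributes $O(L^{-39})$ to $M_{k+1}-M_k$. It also follows that $\omega^\flat$ and the corrector generate a velocity $O(L^{-19}(r+|x|))$. On tracked particles the error in \eqref{eq:keya} is smaller still. Together these terms contribute $O(L^{-17}(1+|y|))$ to $\dot y$.

\medskip
\noindent\textbf{Step 3: the shear.} The plane wave $a_k\kappa h'(Y)$ generates the motion
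\begin{equation}\label{eq:plane}
\dot X=-a_k\kappa|Fe_1|^{-2}h(Y),\qquad\dot Y=0 .
\end{equation}
Over $J$, this displaces $X$ by $-a_kP(1+o(1))h(Y)$.

At time $t_1$ the actual shear equals the plane wave for $|X|\le c\Lambda_*P^{10}$. On $J$, apply \eqref{eq:convert} with $\varsigma=CA\ln L$. The particles with $|Y|\le4$ and $|X|\le C\Lambda_*P^{10}$ move by at most $P^{-80}$ in $Y$, and by at most $\Lambda_*$ in $X$. So on $J$ the shear and the plane wave differ by $O(\kappa P^{-78})$ for $|X|\le c\Lambda_*P^{10}$.

The remaining difference is $O(\kappa P)$. In the $x$ variables it is supported in a strip, at a distance from the origin of at least $cP^{10}$ times the thickness of the strip. Hence on $J$ the two velocities differ by $O(\kappa P^{-8}|x|)$ at tracked particles. Outside $J$ we have $\Lambda\le2\Lambda_*P^{-5}$, and we only use that the velocity of the shear is $O(\kappa P|x|\ln L)$.

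By \eqref{eq:convert} and $\kappa\Lambda_*\tau\le CPn^2$, these two errors displace a particle with $|X|\le5P+|Y|$ by at most $n^CP^{-3}(1+|Y|)$ in $X$ and $P^{-50}(1+|Y|)$ in $Y$.

\medskip
\noindent\textbf{Step 4: the stripe.} Suppose the tracked particles lie in $\{|X|\le5P+|Y|\}$. We estimate their velocity at a point $y$ of this set. Use the first bound in \eqref{eq:KF} on $|Y'|\le C(P+|Y|)$, and use evenness and the second bound beyond. The result is $O(A(P+|Y|)\ln L)$. Its time integral is at most $P^{-90}(1+|Y|)$.

Let $(X_0,Y_0)$ denote the position at time $t_0$. By Steps 2 and 3 and a continuity argument, every tracked particle satisfies
\begin{equation}\label{eq:track}
|Y-Y_0|\le P^{-40}(1+|Y_0|),\qquad|X-X_0+\beta(t)h(Y_0)|\le P^{-2}(1+|Y_0|).
\end{equation}
Here $\beta=0$ before $J$, $0\le\beta\le3P$ on $J$, and $\beta=a_kP(1+o(1))$ after $J$.

By \eqref{eq:labels}, the marked particle has $X_0=P+O(\delta P)$. It is tracked, and it has $Y=3/2$ at time $t_1$. Its final $X$ coordinate is therefore positive if $a_k=\frac12$, and negative if $a_k=2$. By (G4) this coordinate is a positive multiple of $x^k_1(t_3)$. At a fixed point of \eqref{eq:map} it must vanish.

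\medskip
\noindent\textbf{Step 5: the strain of the stripe.} Tracked particles with $|Y_0|\ge P$ contribute $O(A/P)$ to $M_{k+1}-M_k$. Indeed, those with $|Y_0|\sim R$ have area $O(R)$, and the kernel there is $O(R^{-2})$.

Next consider particles with $|Y_0|\le P$ and $h(Y_0)=0$. They lie within distance $C$ of two Lipschitz graphs over the $Y$ axis, on which $|X|\ge P/2$. They contribute at most $CA\int\Lambda(P^2+\Lambda^2Y^2)^{-1}dY=O(A/P)$. The particles with $h(Y_0)\neq0$ and $|Y_0|\notin[1,2]$ have area $O(1/P)$, so they also contribute $O(A/P)$.

There remain the particles with $|Y_0|\in[1,2]$, on which $\chi=1$. They always contribute $O(A/\Lambda)$. Their contribution is $O(A/P)$ before $J$, since then $|X|\ge P/2$, and also on $J$, since then $\Lambda\ge L$. After $J$, those with $\xi Y_0<0$ have $|X|\ge P$ and contribute $O(A/P)$.

We compare the others with the marked particle, using \eqref{eq:labels} and \eqref{eq:track}. Up to an error $O(A\delta)$ in $L^1$, they form the function $Af_1(X)1_{[1,2]}(Y)$ and its even reflection. If $F$ is diagonal, \eqref{eq:strain} gives for this function $E=0$ and
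\[
S=-\frac{2A}\pi\int_1^2\!\!\int\frac{\Lambda^2XYf_1(X)}{(X^2+\Lambda^2Y^2)^2}\,dX\,dY=-c_0A\Lambda^{-2}\big(1+O(\Lambda^{-2})\big).
\]
Since $\int f_1=0$, the factor $I+O(\theta)$ in $F$ changes the strain by $O(\theta A\Lambda^{-2})$. The shear contributes $O(P^{-7})$ and the corrector $O(n^{15}P^{-1}\ln L)$. This proves \eqref{eq:layer}.

\medskip
\noindent\textbf{Step 6: the corrector.} Let $\Delta M=M_{k+1}-M_k$, with off-diagonal entry $\Delta E$. We have $\int|\Delta M|\le CA\tau\ln L\le P^{-90}$. By the preceding steps, the part of $\Delta M$ not due to the corrector is $O(A/P+A/\Lambda)$.

Let $z^+$ and $z^-$ solve $\dot z=M_{k+1}z$ and be vertical at $t_0$ and at $t_3$ respectively. Normalize them, and $z_k$, to have second component $1$ at $t_1$. Differentiating $\det(z^\pm,z_k)$ and using \eqref{eq:ric} gives
\begin{equation}\label{eq:wron}
z^+_1(t_1)-z^-_1(t_1)=\int_{t_0}^{t_3}\frac\Lambda{\Lambda_*}\Big(\Delta E+o(1)|\Delta M|\Big)\,dt .
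\end{equation}
The left side has the sign of $(z_{k+1})_1(t_3)$. The vorticity other than the corrector contributes $O(A\tau/P)=O(n^{14}/(PL))$ to the right side.

The corrector is round at time $t_1$, by \eqref{eq:labels}. The second equation in \eqref{eq:ric} holds for its particles up to an error $O(A\ln L)$, so it stays in the cone $|x_2|\le|x_1|/2$. By \eqref{eq:strain}, its contribution to the integrand always has the sign of $-b_k$. For $|t-t_1|\le1/L$ this contribution has size at least $c|b_k|n^{15}/P$.

Thus \eqref{eq:wron} is negative if $b_k=1$ and positive if $b_k=-1$. At a fixed point of \eqref{eq:map} it vanishes, which is (G4) for $k+1$.
\end{proof}

\begin{lemma}\label{lem:large}
If $C_0$ is large enough, there are $k\le N+1$ and $t\in[t_2,t_3]$ with $|S_k(t)|\ge cn^{4/3}L$.
\end{lemma}

\begin{proof}
Put $I_k(t)=\int_{t_2}^tw_k$ and $\gamma=4c_0A$, and let $\eta$ denote quantities of size $O(n^C/(PL))$. Suppose $n^{14}<k\le N$ is good. Integrating \eqref{eq:layer} gives, for $t\ge t_2$,
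\[
\ln(w_{k+1}/w_k)=\gamma I_k\,(1+O(\epsilon_0))+\eta .
\]
The right side is small. Multiplying by $w_k$ and integrating again gives
\[
\ln(I_{k+1}/I_k)=\tfrac12\gamma I_k\,(1+O(\epsilon_0))+\eta .
\]
From now on $w_k$ and $I_k$ are evaluated at $t_3$. Then \eqref{eq:layer} also gives $\theta_{k+1}\le(1+C\gamma I_k)\theta_k+\eta$. For $k\le n^{14}$ the same relations hold with $\gamma=0$.

We have $w_1=n^{-10}$ and $cw_1/L\le I_1\le C\tau w_1$. While the indices are good, the first relation gives $\sum\gamma I_k\le C\ln n$. Hence $\theta_{k+1}\le n^C/P$, with an exponent independent of $C_0$. We now fix $C_0$ so large that this bound, and the sum of the errors in \eqref{eq:layer} integrated in time, are at most $P^{-1/2}$. Then (G1), (G2) and (G4) pass from $k$ to $k+1$, and only (G3) can fail.

By the second relation, each good step with $k>n^{14}$ decreases $1/I_k$ by at least $\gamma/4$, up to a factor $1+\eta$. But $1/I_1\le CLn^{10}$, while $N\gamma=4c_0Ln^{11}$. So (G3) fails for a first index $k\le N+1$, and there $\epsilon_0<w_k\le2\epsilon_0$.

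If $\epsilon_0$ is small, comparing the two relations gives $I_k/I_1\le C(w_k/w_1)^{2/3}$. Therefore
\[
\frac{w_k}{I_k}\ge c\,\frac{w_1}{I_1}\Big(\frac{w_k}{w_1}\Big)^{1/3}\ge\frac c\tau\,n^{10/3}=cn^{4/3}L .
\]
On the other hand, $\frac d{dt}\ln w_k=-4S_k$ and $t_3-t_2\ge1/L$. These give $w_k/I_k\le C(L+\sup|S_k|)$, and the lemma follows.
\end{proof}

We now place this solution inside the background flow. The statement allows perturbations, which are needed for Theorem \ref{thm:main}.

\begin{prop}\label{prop:main}
There is a constant $C_*$ such that for all large $n$ there are
\begin{itemize}
\item $\omega^\circ\in C_c^\infty$, supported in the disc of radius $\frac12e^{C_*L}$, with $\|\omega^\circ\|_{BMO}\le C/n$ and $\|\omega^\circ\|_{C^1}\le e^{C_*L}$;
\item a dilate $\phi$, of radius between $e^{-C_*L/2}$ and $1$, of a fixed smooth radial probability density supported in $B_1$;
\item a unit vector $\mathbf e$ and a closed interval $\mathcal W\subset[\frac12,2]$ of length $e^{-C_*L}$,
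\end{itemize}
with the following property. Let $\omega$ solve \eqref{eq:pert} with $D=0$ and $\omega(0)=\omega^\circ$. Assume that $|e|\le e^{-C_*L}$ on the disc of radius $e^{C_*L}$, that $\|f\|_{C^1}\le e^{-C_*L}$, and that $f$ is supported in $2\,\mathrm{supp}\,\phi$. Then
\begin{equation}\label{eq:compress}
\int\phi\;\mathbf e\cdot(\nabla u)\mathbf e\,dx\le-nL\qquad\text{for }t\in\mathcal W .
\end{equation}
\end{prop}

\begin{proof}
Denote the solution constructed above by $\bar\omega$, and take $k$ and $t$ from Lemma \ref{lem:large}. Let $\bar\phi$ be the bump of radius $\rho_k$. Integrating by parts and using \eqref{eq:keyb}, we get $\int\bar\phi\,(D+\nabla\bar u)=M_k+O(A)$. So for $\mathbf e=e_1$ or $e_2$,
\[
\int\bar\phi\;\mathbf e\cdot(D+\nabla\bar u)\mathbf e\le-4nL .
\]
The time derivative of the left side is at most $e^{CL}$. The bound $-2nL$ thus holds on an interval of length $e^{-CL}$.

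Let $\lambda=e^{-C_1L}$, with $C_1$ large. Shift time by $1$. Let $\omega^\circ$ be the sum of $\omega^{\rm out}(-1)$ and $\tilde\omega(\cdot/\lambda)$, where $\tilde\omega$ is $\bar\omega(-1)$ mollified at scale $\lambda$. Let $\phi=\lambda^{-2}\bar\phi(\cdot/\lambda)$, and take $C_*$ much larger than $C_1$. Split $\omega$ into an outer and an inner part, both transported by the total velocity, and assign the source to the inner part. In the following, $C$ does not depend on $C_1$.

Suppose the outer part lies in $\{e^{-3L}\le|x|\le e^{3L}\}$ and the inner part in $\{|x|\le e^{CL}\lambda\}$. The inner part acts on the outer one with velocity at most $e^{CL}\lambda^2$. By Lemma \ref{lem:stab}, the outer velocity is within $e^{CL}\lambda^2$ of $u^{\rm out}$ in $L^2$. The same bound holds pointwise near the origin, where the difference is harmonic.

After rescaling by $\lambda$, the inner part therefore solves \eqref{eq:pert} with the matrix $D$ of Lemma \ref{lem:back} and with errors at most $e^{CL}\lambda$. By \eqref{eq:crude} and Lemma \ref{lem:stab}, its velocity is within $e^{CL}\lambda$ of $\bar u$ in $L^2$. The trajectory bound in Lemma \ref{lem:stab} improves both assumptions on the supports, so they hold throughout. After an integration by parts, \eqref{eq:compress} follows.
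\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inflation}]
Take $e=f=0$ in Proposition \ref{prop:main}, and rescale the solution to $n^{1/2}\omega(n^{1/2}t,e^{2C_*L}x)$. The initial BMO norm is $O(n^{-1/2})$, and the support shrinks to the origin as $n\to\infty$. At a time $O(n^{-1/2})$, the average of $\nabla u$ against a bump of radius at least $e^{-3C_*L}$ has size at least $n^{3/2}L$. Such an average is at most $CL\|u\|_{LL}$. Hence $\|u\|_{LL}\ge cn^{3/2}$, and we take $n$ large.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We use the following result of \cite{DS}, in the form given in \cite[Theorem 1.3]{Sz}.

\begin{prop}\label{prop:ci}
Let $v$ be a bounded, continuous, divergence-free field of finite energy on $(0,T)\times\R^2$. Let $R$ be a bounded continuous symmetric matrix field with bounded support, which at each point is either zero or positive definite, and is not identically zero. Assume that
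\begin{equation}\label{eq:sub}
\pr_tv+\mathrm{div}(v\otimes v+R)+\nabla p=0
\end{equation}
with a continuous pressure. Then there are infinitely many bounded weak solutions $w$ of \eqref{eq:Euler} such that, almost everywhere, $|w|^2=|v|^2+\tr R$, and $w=v$ where $R=0$.
\end{prop}

We need a pair $(v,R)$ whose energy $|v|_2^2+\int\tr R$ does not increase, although $R$ starts from zero. The stress $R$ takes energy from $v$ when it is aligned with a direction of compression. By Proposition \ref{prop:main}, this can happen fast enough for $\int\tr R$ to grow from zero while $R$ remains too small to disturb the flow.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $L=n^b$, so that $b=100C_0$. Let $j_0$ be large and $T=2^{-j_0}$. For $j\ge j_0$ put
\[
n_j=4^j,\qquad L_j=n_j^b,\qquad\Gamma_j=jL_j,\qquad d_j=e^{-\Gamma_j},\qquad\varrho_j=e^{-10\Gamma_j}.
\]

\medskip
\noindent\textbf{The initial data.} Apply Proposition \ref{prop:main} with $n=n_j$. Choose at most $e^{CL_j}$ numbers $\lambda\in[2^{j-2},2^{j+3}]$ such that the interiors of the intervals $\lambda^{-1}\mathcal W$ cover $[2^{-j-1},2^{-j}]$. For each of them take a copy $\lambda\omega^\circ(\cdot/\varrho_j)$. Center these copies at equally spaced points of a quarter of the circle $|x|=d_j$, and add their rotations about the origin by multiples of $\pi/2$. We call the resulting functions the \emph{pieces of generation} $j$.

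Let $\omega_0$ be the sum of all pieces and of a smooth radial function supported in $\{\frac12<|x|<1\}$, chosen to make the total integral zero. The radial function can be taken arbitrarily small in $C^1$ when $j_0$ is large.

Generation $j$ has $L^1$ norm at most $e^{CL_j}\varrho_j^2$, and $W^{1,p}$ norm at most $e^{CL_j}\varrho_j^{2/p-1}$. So $\omega_0\in W^{1,p}$ for $p<2$.

A disc of radius below $e^{-2\Gamma_j}$ meets at most one piece of generation $j$. On larger discs the average of this generation is negligible, by the $L^1$ bound. Hence its BMO norm is at most $C\lambda/n_j\le C2^{-j}$. Its gradient is at most $2^{-j}e^{11\Gamma_j}$, so on discs of radius $r\le e^{-12\Gamma_j}$ its oscillation is at most $C2^{-j}r^{1/12}$. Summing over $j$ gives \eqref{eq:osc} with $\alpha=1/(3b)$, if $j_0$ is large.

\medskip
\noindent\textbf{The approximate solutions.} Index the pieces by $i$. Let $\phi_i$ be the rescaled density, of integral one, and $\mathbf e_i$ the direction belonging to the $i$-th piece. Take a continuous, locally finite partition of unity $\psi_i(t)$ on $(0,T]$, subordinate to the intervals $\lambda^{-1}\mathcal W$ and equal on the four rotated copies of each piece. Put
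\[
\mathcal E(t)=\exp(-t^{-2b-1}),\qquad G_i=\tfrac14I+\tfrac12\mathbf e_i\otimes\mathbf e_i .
\]
Keep only the generations $j\le j_1$, and adjust the radial function so that the mean is still zero. Solve \eqref{eq:sub} with
\begin{equation}\label{eq:R}
R=\mathcal E(t)\sum_i\psi_i(t)\,\phi_i\big(x-X_i(t-\varrho_j^2)\big)\,G_i ,
\end{equation}
where $j$ is the generation of $i$. Each piece of vorticity is transported by $v$ and receives the source generated by its own term in \eqref{eq:R}. The curve $X_i$ starts at the center of the $i$-th piece and moves with the velocity generated by all the other vorticity.

Because of the delay in \eqref{eq:R}, this is a forced Euler equation with a known smooth force on successive time steps. It has a global solution, which keeps the fourfold symmetry. On the support of $\psi_i$ we have $\mathcal E\le\exp(-c2^jL_j)$, which is smaller than any fixed power of $\varrho_j$.

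We claim that each piece of generation $j$, together with its curve $X_i$, stays within $e^{-3\Gamma_j/2}$ of its initial center. We also claim that the radial part stays in $\{|x|>\frac14\}$. Assume these bounds up to some time.

The velocity generated by all generations $j'\ge j$ is at most $e^{CL_j}\varrho_j$. Distinct pieces of generation $j$ are at distance at least $e^{-5\Gamma_j/4}$ from each other, and from all later generations. So the velocity gradient which the other pieces of generation $j$ and the later generations induce near the given piece is at most $\varrho_j$.

By the fourfold symmetry, the velocity of the earlier generations and the radial part vanishes at the origin together with its gradient. Since $\Gamma_{j-1}\le\Gamma_j/100$, on $\{|x|\le2d_j\}$ this velocity is at most $Cd_j^2d_{j-1}^{-3}\le e^{-7\Gamma_j/4}$, and its gradient is at most $e^{-3\Gamma_j/4}$. The radial part moves only slightly, as the velocity is uniformly small. The assumed bounds are thereby improved, and the claim follows.

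Now center the $i$-th piece at $X_i$ and undo its scaling in space and time. It solves \eqref{eq:pert} with $D=0$, and with $e$ and $f$ of size at most $e^{-\Gamma_j/2}\ll e^{-C_*L_j}$. The delay shifts $\phi_i$ by $O(\varrho_j)$ in these units, which is negligible. So Proposition \ref{prop:main} applies. Since $\tr\nabla v=0$, on the support of $\psi_i$ we get
\begin{equation}\label{eq:work}
\int\phi_i\big(x-X_i(t-\varrho_j^2)\big)\,G_i:\nabla v\,dx\le-\tfrac14\lambda n_jL_j\le-c\,8^jL_j\le-c\,t^{-2b-3}.
\end{equation}

\medskip
\noindent\textbf{The limit.} The vorticity of generation $j$ is bounded by $e^{Cj}$ and supported on a set of area at most $e^{-\Gamma_j}$. The total vorticity is therefore bounded in $L^1\cap L^q$ for every $q<\infty$, uniformly in $j_1$. It has mean zero and bounded support.

Along a subsequence $j_1\to\infty$, the velocities converge uniformly and in $C([0,T];L^2)$, and each $X_i$ converges uniformly. We obtain a continuous solution of \eqref{eq:sub}, \eqref{eq:R} with $v(0)=\mathcal K*\omega_0$. Its pressure is continuous, since $v$ and $R$ are H\"older continuous in space uniformly in time. The stress $R$ tends to zero uniformly as $t\to0$, and $\int\tr R=\mathcal E$.

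The same argument with $R=0$ gives the solution in (i).

The energy identity for the approximations is $\frac d{dt}|v|_2^2=2\int R:\nabla v$. By \eqref{eq:work}, the limit satisfies
\[
\frac d{dt}\big(|v|_2^2+\mathcal E\big)\le\Big(-c\,t^{-2b-3}+(2b+1)t^{-2b-2}\Big)\mathcal E<0\qquad\text{on }(0,T),
\]
provided $j_0$ is large. Proposition \ref{prop:ci} now gives infinitely many weak solutions whose energy is strictly decreasing and tends to the initial energy as $t\to0$. They attain the initial velocity strongly in $L^2$. Indeed, they are bounded, and they agree with $v$ outside a set whose measure tends to zero with $t$.

To obtain solutions which conserve energy, replace $R$ by $R+\sigma(t)(\tr R)I$, where
\[
2\sigma\mathcal E=|v(0)|_2^2-|v(t)|_2^2-\mathcal E\ge0 .
\]
This changes only the pressure in \eqref{eq:sub}. For $t\approx2^{-j}$ the energy identity gives $\sigma\mathcal E\le\exp(-c2^jL_j)$, so the new stress is still bounded. Proposition \ref{prop:ci} applies again, and the resulting solutions have constant energy.

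Finally, the scaling $u\mapsto Tu(Tt,x)$ changes the time interval to $[0,1]$ and only decreases the initial vorticity.
\end{proof}

\section{Open Problems}

\subsection{Problem 1: Vorticity in $H^1$}

Is the admissible solution unique for every compactly supported, mean-zero $\omega_0\in H^1(\R^2)$? Our data miss $H^1$ for two reasons. The background flow has oscillation $1/n$ on about $L$ scales, with very sharp transitions, and the stripes start as very thin sheets. A counterexample along these lines would require the flow to produce both structures from $H^1$ data.

\subsection{Problem 2: Non-uniqueness with integrable vorticity}

Can two different solutions with vorticity in $L^\infty_tL^q$, for some $q>2$, start from the same $\omega_0\in\mathrm{BMO}$? In Section 3 the stress passes energy from one piece to the next without loss. Solutions with vorticity in $L^q$ would have to pass a perturbation through the Biot--Savart law, as in \cite{Ch,Co,HQSZ}, and the loss in that transfer would have to be overcome.

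\end{document}
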